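# Counterexamples to the Feigin–Loktev conjecture on fusion products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Loktev conjectured that the fusion product of cyclic graded modules over the current algebra of a simple Lie algebra is independent of the evaluation parameters and associative. We show that both assertions are false for every simple Lie algebra, already for the graded characters of three highest weight modules. In every rank at least three, both are false even for irreducible modules with their highest weight vectors.

## 1. Introduction

Let $\mathfrak g$ be a finite-dimensional complex simple Lie algebra and $\mathfrak g[t]=\mathfrak g\otimes\mathbb C[t]$. For a $\mathfrak g[t]$-module $M$, let $M^z$ be its twist by $t\mapsto t+z$. Let $M_1,\dots,M_N$ be finite-dimensional graded modules with cyclic vectors $v_a$, and let $z_1,\dots,z_N\in\mathbb C$ be distinct. By [FL, Prop. 1.4], the module $T(z)=\bigotimes_a M_a^{z_a}$ is generated by $v=\bigotimes_a v_a$. The *fusion product* $M_1*\cdots*M_N(z)$ is its associated graded module for the filtration by degree in $t$,
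$$F^dT(z)=U(\mathfrak g[t])_{\le d}\,v .$$
It is unchanged by affine transformations of the parameters, so $M_1*M_2$ involves no choice.

**Conjecture** (Feigin–Loktev [FL, Conj. 1.8]).

1. The module $M_1*\cdots*M_N(z)$ does not depend on $z$, up to isomorphism.
2. The fusion product is associative, up to isomorphism.

The weaker assertion that the graded character of a fusion product of $\mathfrak g$-modules does not depend on $z$ appears in [FL, §1.2].

### Previous results

The earlier results known to us are all positive. Independence of the parameters has been proved for:

- irreducible $\mathfrak{sl}_2$-modules [FL, FF, CV];
- local Weyl modules [CL, FoL, N1];
- Kirillov–Reshetikhin modules, first for graded characters [AK, DK] and then for modules [N2];
- the products $D(1,\theta)^{*m}*V(\theta)^{*n}$, where $\theta$ is the highest root and $D(\ell,\lambda)$ is the Demazure module of level $\ell$ [R];
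- the powers $V(\lambda)^{*N}$ for simply laced $\mathfrak g$, and related products [KL];
- the products $D(\ell_1,\ell_1\lambda_1)*\cdots*D(\ell_p,\ell_p\lambda_p)*D(\ell,\mu)$ with $\ell_1\ge\dots\ge\ell_p\ge\ell$ and $\mathfrak g$ simply laced, where associativity also holds [D].

Khoroshkin and Makedonskyi recently proved both properties for Garsia–Haiman modules [KM1]. In November 2026 they record both general questions as open [KM2, §2.1].

### New results

A *highest weight module* will mean a finite-dimensional graded $\mathfrak g[t]$-module generated by a weight vector of degree zero that is killed by $\mathfrak n^+[t]$ and $t\mathfrak h[t]$. This vector is always taken as the cyclic vector. Irreducible $\mathfrak g$-modules $V(\lambda)$, with $t\mathfrak g[t]$ acting by zero, are examples. The class is closed under fusion.

**Theorem A.** *Let $\mathfrak g$ have rank at least $3$.*

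1. *There are five irreducible $\mathfrak g$-modules $V_\circ,V_1,\dots,V_4$ such that the isomorphism class of $V_\circ*V_1*\cdots*V_4(z_\circ,z_1,\dots,z_4)$ determines $(z_1,\dots,z_4)$ up to an affine transformation.*
2. *For $A=V_1*V_2$, $B=V_\circ*V_3$ and $C=V_4$, we have $(A*B)*C\not\cong A*(B*C)$.*
3. *There are eleven irreducible $\mathfrak g$-modules for which the graded dimension of the fusion product depends on the parameters.*

For $\mathfrak{sl}_4$, the five highest weights in (1) are
$$2\omega_1+4\omega_2+2\omega_3,\qquad \omega_2+2\omega_3,\qquad 2\omega_1+\omega_2,\qquad \omega_3,\qquad \omega_1 .$$

**Theorem B.** *For every simple $\mathfrak g$, including $\mathfrak{sl}_2$, there are highest weight modules $M_+,M_-,M'$ with the following properties.*

1. *The graded character of $M_+*M_+*M'(z)$ for $z_1+z_2=2z_3$ differs from its graded character at every other $z$.*
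2. *The modules $(M_+*M_-)*M'$ and $M_+*(M_-*M')$ have different graded characters.*

Three factors is the least possible number.

### Method

Ravinder [R], following Chari and Venkatesh [CV], finds a grade-shifted smaller fusion product inside a larger one. It is generated by a high-degree current applied to the cyclic vector. Such currents are controlled by polynomials vanishing at the evaluation points, and exactness follows from a dimension count.

Our construction is similar, with a different vanishing polynomial for each root (Lemma 2). This isolates a part of the fusion filtration that equals the degree filtration on the functions on an explicit finite set, as in the orbit method of Garsia and Procesi [GP]. Two points then give Theorem A(1) and A(2), and eight points give A(3). Theorem B uses the description of weight spaces by symmetric polynomials, in the spirit of Feigin and Stoyanovsky [FS].

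## 2. Preliminaries

Let $\Phi^+$ be the set of positive roots and $\alpha_i$ the simple roots, with coroots $h_i$. Let $f_\beta$ be a root vector of weight $-\beta$, and put $f_i=f_{\alpha_i}$. Let $\mathfrak n=\bigoplus_{\beta\in\Phi^+}\mathbb Cf_\beta$ and $U=U(\mathfrak n[t])$. For a set $J$ of nodes, $\Phi_J$ denotes the positive roots supported on $J$, and $\mathfrak n_J$ the corresponding subalgebra.

For highest weight modules, $v\in T(z)$ is killed by $\mathfrak n^+[t]$ and is an eigenvector of $\mathfrak h[t]$. Hence $F^dT(z)=U_{\le d}\,v$. A vector has *depth* $\eta$ if its weight is $\operatorname{wt}(v)-\eta$.

The top weight space of a highest weight module is a line. Therefore **the annihilator in $U$ of the cyclic vector is an isomorphism invariant**.

To treat iterated products we let points collide. Write $I(z)\subset U$ for the annihilator of $v\in T(z)$. Call an element $X(z)\in U[z_1,\dots,z_N]$ *valid* for $(M_1,\dots,M_N)$ if $X(z)\in I(z)$ whenever the $z_a$ are distinct. Call a linear map $\phi:U\to\mathbb C[z_1,\dots,z_N]$ *valid* if its value $\phi_z$ vanishes on $I(z)$ whenever the $z_a$ are distinct.

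**Lemma 1.** *If $X$ or $\phi$ is valid for highest weight modules $(M_1,\dots,M_N)$, then its restriction to $z_1=z_2$ is valid for $(M_1*M_2,M_3,\dots,M_N)$.*

*Proof.* Let $F^\bullet$ be the filtration of $M_1^1\otimes M_2^0$. The Rees module $\bigoplus_d\zeta^dF^d$ is free of finite rank over $\mathbb C[\zeta]$. Let $x\otimes t^k$ act on it by $\zeta^k(x\otimes t^k)$. Its fibre at $0$ is $M_1*M_2$. Since the $M_a$ are graded, its fibre at $\zeta\ne0$ is $M_1^\zeta\otimes M_2^0$.

Fix distinct $z_2,\dots,z_N$, twist this family by $z_2$, and tensor with the remaining factors. We obtain a polynomial family of module structures $T_\zeta$ on one vector space. Its annihilators are $I_\zeta=I(z_2+\zeta,z_2,\dots,z_N)$ for small $\zeta\neq0$, and
$$T_0=(M_1*M_2)^{z_2}\otimes M_3^{z_3}\otimes\cdots\otimes M_N^{z_N}.$$
The claim for $X$ follows by continuity.

As $T_0$ is cyclic, we may choose $Y_j\in U$ such that the $Y_jv$ form a basis of $T_\zeta$ for all small $\zeta$. If $Y\in I_0$, then $Y-\sum_j c_j(\zeta)Y_j\in I_\zeta$ for some $c_j(\zeta)$ tending to $0$. Apply $\phi$ and let $\zeta\to0$. ∎

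## 3. A dimension count

Fix $\eta=\sum\eta_i\alpha_i$ with $\eta_i\in\mathbb Z_{\ge0}$. For each factor $a$, fix a set of nodes $J_a$ and a dominant weight $\lambda_a$ such that
$$\lambda_a(h_i)\ge\eta_i\qquad\text{for all } i\notin J_a. \tag{1}$$
Put $T=\bigotimes_a V(\lambda_a)^{z_a}$, $E_a=U(\mathfrak n_{J_a})v_a$ and $E=\bigotimes_a E_a\subset T$. Define
$$p_\beta(t)=\prod_{a:\ \beta\notin\Phi_{J_a}}(t-z_a),\qquad \mathfrak k=\bigoplus_{\beta\in\Phi^+}f_\beta\otimes p_\beta\,\mathbb C[t].$$
If $\beta$, $\gamma$ and $\beta+\gamma$ are positive roots, then $p_{\beta+\gamma}$ divides $p_\beta p_\gamma$. So $\mathfrak k$ is a Lie subalgebra. The element $f_\beta\otimes t^kp_\beta$ acts on $T$ as
$$\sum_{a:\ \beta\in\Phi_{J_a}}z_a^k\,p_\beta(z_a)\,f_\beta^{(a)}, \tag{2}$$
where $f_\beta^{(a)}$ acts on the factor $a$. Thus $\mathfrak k$ preserves $E$.

Let $\mathcal M$ be the set of ordered monomials in the elements $f_\beta\otimes t^k$ with $k<\deg p_\beta$. By the Poincaré–Birkhoff–Witt (PBW) theorem, $U=\bigoplus_{m\in\mathcal M}m\,U(\mathfrak k)$.

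**Lemma 2.** *The map $\bigoplus_{m\in\mathcal M}m\otimes E\to T$ is bijective in depth $\eta$.*

*Proof.* It is surjective because $T=Uv$. The character of its source is
$$\prod_a\Big(\operatorname{ch}E_a\prod_{\beta\notin\Phi_{J_a}}(1-e^{-\beta})^{-1}\Big).$$
The $a$-th factor is the character of $U(\mathfrak n)\big/\sum_{i\in J_a}U(\mathfrak n)f_i^{\lambda_a(h_i)+1}$, with generator of weight $\lambda_a$. The module $V(\lambda_a)$ has the same presentation with $i$ running over all nodes. By (1), the additional relations do not affect any depth $\le\eta$. So source and target have equal dimension in depth $\eta$. ∎

Write $T_\eta$ and $E_\eta$ for the parts of depth $\eta$. Let $\operatorname{pr}:T_\eta\to E_\eta$ be the projection onto the summand $m=1$. A *$\mathfrak k$-monomial* is a product $Y=\prod_l(f_{\gamma_l}\otimes t^{k_l}p_{\gamma_l})$, and its degree is $\sum_l(k_l+\deg p_{\gamma_l})$.

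The $p_\beta$ are monic, so the PBW decomposition above holds over $\mathbb C[z]$. Neither division by $p_\beta$ nor reordering raises the degree in $t$. This gives:

> **(P)** If $X\in U_{\le d}$ has depth $\eta$, then $\operatorname{pr}(Xv)$ is a linear combination of vectors $Yv$, where the $Y$ are $\mathfrak k$-monomials of degree $\le d$. The coefficients are polynomials in $z$.

## 4. A cycle of four roots

Let $\mathfrak g$ have rank at least $3$. Its diagram contains a subdiagram of type $A_3$, $B_3$ or $C_3$, whose nodes we number $1,2,3$ as in Bourbaki. The following table defines roots $\beta_s$, sets $J_s$ and weights $\mu_s$. The index $s\in\{1,2,3,4\}$ is read cyclically.

| | $s=1$ | $s=2$ | $s=3$ | $s=4$ |
|---|---|---|---|---|
| $\beta_s$ in $A_3$ | $\varepsilon_1-\varepsilon_3$ | $\varepsilon_2-\varepsilon_3$ | $\varepsilon_2-\varepsilon_4$ | $\varepsilon_1-\varepsilon_4$ |
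| $\beta_s$ in $C_3$ | $\varepsilon_1-\varepsilon_3$ | $\varepsilon_2-\varepsilon_3$ | $2\varepsilon_2$ | $\varepsilon_1+\varepsilon_2$ |
| $J_s;\mu_s$ in $A_3,C_3$ | $\{1,2\};\omega_2$ | $\{2,3\};\omega_2$ | $\{1,2,3\};\omega_3$ | $\{1,2,3\};\omega_1$ |
| $\beta_s$ in $B_3$ | $\varepsilon_2-\varepsilon_3$ | $\varepsilon_2$ | $\varepsilon_1+\varepsilon_2$ | $\varepsilon_1-\varepsilon_3$ |
| $J_s;\mu_s$ in $B_3$ | $\{2,3\};\omega_2$ | $\{1,2,3\};\omega_3$ | $\{1,2,3\};\omega_1$ | $\{1,2\};\omega_2$ |

Let $u_s$ be the highest vector of $V(\lambda)$, where $\lambda$ is any dominant weight agreeing with $\mu_s$ on the $h_i$ with $i\in J_s$. Then:

- **(S1)** The vectors $f_{\beta_1},\dots,f_{\beta_4}$ commute.
- **(S2)** We have both $\beta_j\in\Phi_{J_s}$ and $f_{\beta_j}u_s\ne0$ exactly when $j\in\{s,s+1\}$.
- **(S3)** Write $\{\beta_s,\beta_{s+1}\}=\{\beta,\gamma\}$, where $\beta$ is the root of odd index. Then $f_\beta^2u_s=f_\gamma f_\beta u_s=0$.

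Indeed, no sum $\beta_i+\beta_j$ is a root, which gives (S1). The supports of the four roots are, in cyclic order, $\{1,2\},\{2\},\{2,3\},\{1,2,3\}$, which gives (S2).

For (S3) we may take $\lambda=\mu_s$, since $\beta,\gamma\in\Phi_{J_s}$. In every column of the table, $\langle\mu_s,\beta^\vee\rangle=1$ and $(\mu_s-\beta,\gamma)\le0$. Thus $f_\beta u_s$ is an extremal vector, killed by both $f_\beta$ and $f_\gamma$.

Fix $n,K\ge1$ and set
$$(m_1,m_2,m_3,m_4)=(2n-1,\,1,\,2n-1,\,1),\qquad \eta=\sum_jm_j\beta_j=\sum_i\eta_i\alpha_i .$$
Introduce a fifth type $\circ$, with $J_\circ=\varnothing$ and $\mu_\circ=0$. For each of the five types put
$$\lambda_s=\mu_s+\sum_{i\notin J_s}\eta_i\,\omega_i .$$
Let $T$ have $n$ factors $V(\lambda_s)$ of each type $s=1,\dots,4$, called *active*, and $K$ factors $V(\lambda_\circ)$. Condition (1) holds, so Section 3 applies. Put $D=\sum_jm_j\deg p_{\beta_j}$.

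A *placement* $c$ assigns to each active factor $a$ of type $s$ a root $c(a)\in\{\beta_s,\beta_{s+1}\}$, so that each $\beta_j$ is used exactly $m_j$ times. Let $\Gamma$ be the set of placements. For $c\in\Gamma$ put
$$w_c=\Big(\prod_{a\text{ active}}p_{c(a)}(z_a)\,f_{c(a)}^{(a)}\Big)v\in E_\eta .$$
These vectors are linearly independent, and their span $W$ does not depend on $z$. Define $\iota:\mathbb C^\Gamma\to W$ by $\iota(\varphi)=\sum_c\varphi(c)w_c$.

Consider polynomials in four groups of variables, of sizes $m_1,\dots,m_4$, that are symmetric in each group. Such a polynomial defines a function on $\Gamma$: substitute $\{z_a:c(a)=\beta_j\}$ for the $j$-th group. Let $\mathcal P_r\subset\mathbb C^\Gamma$ be the space of functions obtained from polynomials of degree $\le r$.

**Proposition 3.**

(a) *$\iota(\mathcal P_r)\subset F^{D+r}T$ for all $r\geq 0$.*

(b) *There is a linear map $\pi:T_\eta\to\mathbb C^\Gamma$ with $\pi\iota=\mathrm{id}$ and $\pi(F^{D+r}T_\eta)\subset\mathcal P_r$ for $0\le r<K$. For fixed $X\in U$ of depth $\eta$ and $c\in\Gamma$, the value $\pi(Xv)(c)$ is a polynomial in $z$.*

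*Proof.* (a) Consider a $\mathfrak k$-monomial of the form
$$Y=\prod_{j=1}^4\prod_{l=1}^{m_j}\big(f_{\beta_j}\otimes t^{k_{jl}}p_{\beta_j}\big). \tag{3}$$
Its degree is $D+\sum k_{jl}$. Expand $Yv$ using (2).

Factors of type $\circ$ receive no operator. By (S1)–(S3), and because $m_2=m_4=1$, a term vanishes if some active factor receives two operators. There are $4n$ operators and $4n$ active factors, so in a nonzero term each active factor receives exactly one. Therefore
$$Yv=\iota(\varphi_Y),\qquad \varphi_Y(c)=\prod_{j=1}^4\ \sum_{(a_1,\dots,a_{m_j})}\ \prod_l z_{a_l}^{k_{jl}}, \tag{4}$$
where the sum runs over the orderings of $c^{-1}(\beta_j)$. Each sum is a nonzero multiple of a monomial symmetric polynomial. So the $\varphi_Y$ with $\sum k_{jl}\le r$ span $\mathcal P_r$.

(b) For $a$ of type $s$ and $\beta\in\{\beta_s,\beta_{s+1}\}$, choose a linear form $\ell_{a,\beta}$ on $E_a$ that vanishes outside depth $\beta$ and satisfies $\ell_{a,\beta}(f_\beta v_a)=1$. For $a$ of type $\circ$, identify $E_a=\mathbb Cv_a$ with $\mathbb C$. Define
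$$\pi(w)(c)=\Big(\bigotimes_{a\text{ active}}\frac{\ell_{a,c(a)}}{p_{c(a)}(z_a)}\Big)(\operatorname{pr}w).$$
Then $\pi\iota=\mathrm{id}$. By (P), it suffices to prove the other claims for vectors $Yv$ with $Y$ a $\mathfrak k$-monomial.

Expand $Yv$ by (2). In a term contributing to $\pi(Yv)(c)$, each active factor $a$ receives roots $\gamma_1,\dots,\gamma_e$ with sum $c(a)$. Let $p_\circ$ be the product of $t-z_b$ over the $K$ factors $b$ of type $\circ$. By the definition of the $p_\beta$,
$$p_\circ^{\,e-1}\,p_{c(a)}\quad\text{divides}\quad p_{\gamma_1}\cdots p_{\gamma_e}\quad\text{in }\mathbb C[t,z]. \tag{5}$$
Hence the denominators in $\pi$ cancel, which proves polynomiality.

If $e>1$ for some $a$, then (5) gives $\deg Y\ge D+K$. So if $\deg Y\le D+r<D+K$ and $\pi(Yv)\ne0$, then $Y$ has the form (3). In that case $\pi(Yv)=\varphi_Y\in\mathcal P_r$. ∎

## 5. Proof of Theorem A

### Parts (1) and (2)

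Take $n=K=1$ and $V_s=V(\lambda_s)$. There are exactly two placements, $c(s)=\beta_s$ and $c'(s)=\beta_{s+1}$. Put
$$\Delta=(\Delta_1,\dots,\Delta_4)=(z_1-z_4,\ z_2-z_1,\ z_3-z_2,\ z_4-z_3).$$
Let $Y=\prod_j(f_{\beta_j}\otimes p_{\beta_j})$. Let $Y_s$ be the same product with $p_{\beta_s}$ replaced by $tp_{\beta_s}$. The top component of $Y_s$ is
$$\overline Y_s=\prod_j\big(f_{\beta_j}\otimes t^{\deg p_{\beta_j}+\delta_{js}}\big).$$
It has degree $D+1$ and does not depend on $z$.

By (4), $Yv=w_c+w_{c'}$ and $Y_sv=z_sw_c+z_{s-1}w_{c'}$. Thus $(Y_s-z_{s-1}Y)v=\Delta_sw_c$, and the elements
$$X_{rs}=\Delta_r(Y_s-z_{s-1}Y)-\Delta_s(Y_r-z_{r-1}Y)$$
are valid in the sense of Section 2.

Define $\phi(X)=\pi(Xv)(c)-\pi(Xv)(c')$ in depth $\eta$, and $\phi=0$ in all other depths. By Proposition 3(b), $\phi$ is a valid map $U\to\mathbb C[z]$. Since $\mathcal P_0$ consists of the constants, we have the polynomial identities
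$$\phi(U_{\le D})=0,\qquad \phi(\overline Y_s)=\phi(Y_s)=\Delta_s. \tag{6}$$

Let $\bar v$ be the cyclic vector of the fusion product. We claim that for $\xi\in\mathbb C^4$,
$$\sum_s\xi_s\overline Y_s\,\bar v=0\quad\Longleftrightarrow\quad\sum_s\xi_s\Delta_s=0. \tag{7}$$
The degree $D+1$ components $\Delta_r\overline Y_s-\Delta_s\overline Y_r$ of the $X_{rs}$ kill $\bar v$. As $\Delta\ne0$, their coefficient vectors span the hyperplane on the right of (7). Conversely, if the left side holds, then $\sum\xi_s\overline Y_s-X\in I(z)$ for some $X\in U_{\le D}$. Applying $\phi_z$ and using (6) gives the right side.

By (7), the isomorphism class of the fusion product determines the line $\mathbb C\Delta$. This line determines $(z_1,\dots,z_4)$ up to an affine transformation, which proves (1).

The proof of (7) used only the validity of $X_{rs}$ and $\phi$, the identities (6), and $\Delta\neq0$. By Lemma 1, applied three times, (7) therefore also holds in the following two cases:

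- for $(A*B)*C$, with $z_1=z_2=z_3=z_\circ\ne z_4$, where $\Delta$ is proportional to $(1,0,0,-1)$;
- for $A*(B*C)$, with $z_1=z_2\ne z_3=z_4=z_\circ$, where $\Delta$ is proportional to $(1,0,-1,0)$.

So $\overline Y_3$ kills the cyclic vector of the first module but not that of the second. This proves (2).

### Part (3)

Take $n=2$ and $K=3$, giving eleven factors. Let $Z_s$ be the set of the two parameters of type $s$, and put $Q_s(t)=\prod_{x\in Z_s}(t-x)$.

A placement is determined by the point $x\in Z_1\cup Z_2$ receiving $\beta_2$ and the point $y\in Z_3\cup Z_4$ receiving $\beta_4$. Exactly three of the four points of $Z_4\cup Z_1$ must receive $\beta_1$. Hence
$$\Gamma=(Z_1\times Z_3)\sqcup(Z_2\times Z_4).$$
Let $u$ be the function equal to $x$ on the first block and to $y$ on the second. Up to additive constants, the $k$-th power sums of the four groups of variables are
$$-u^k,\qquad x^k,\qquad -(x+y-u)^k,\qquad y^k.$$
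So $\mathcal P_r$ consists of the polynomials of degree $\le r$ in $x,y,u$, viewed as functions on eight points.

*Generic parameters.* Suppose that $Q_1/Q_4$ takes different values at the two points of $Z_2$. This is a dense open condition. We show that $\mathcal P_2=\mathbb C^\Gamma$.

The functions $1,x,y,xy$ restrict to a basis on the first block. The four functions
$$u-x,\qquad (u-x)x,\qquad (u-x)y,\qquad Q_1(x)$$
lie in $\mathcal P_2$ and vanish on that block. It suffices to show that they are independent on the second block. There, after division by $y-x$, they become $1,\ x,\ y$ and $G=Q_1(x)/(y-x)$. Writing $Z_4=\{y_1,y_2\}$, we have
$$G(x,y_1)-G(x,y_2)=(y_2-y_1)\,Q_1(x)/Q_4(x).$$
This is not constant on $Z_2$, so $G$ is not in the span of $1,x,y$. Thus $\mathcal P_2=\mathbb C^\Gamma$, and Proposition 3(a) gives $W\subset F^{D+2}T(z)$.

*Symmetric parameters.* Take $Z_s=\{s,-s\}$, and put the three remaining points at $5,6,7$. Negation acts freely on $\Gamma$, so the odd functions form a space of dimension $4$. The odd part of $\mathcal P_2$ is spanned by $x,y,u$. Hence $\mathcal P_2\ne\mathbb C^\Gamma$. Since $2<K$, Proposition 3(b) gives $W\not\subset F^{D+2}T(z)$.

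The subspace $F^{D+2}T(z)$ is spanned by finitely many vectors depending polynomially on $z$. If its dimension were constant, it would vary continuously in a Grassmannian. The condition $W\subset F^{D+2}T(z)$ would then be closed. But this condition holds on a dense set and fails at the symmetric point. So $\dim F^{D+2}T(z)$ is not constant, which proves (3). ∎

## 6. Proof of Theorem B

Let $\mathfrak g$ be any simple Lie algebra. Fix a simple root $\alpha$, with fundamental weight $\omega$, and put $f=f_\alpha$.

In a highest weight module, the space of depth $j\alpha$ is a quotient of $S^j(\mathbb C[t])$, by the map $q_1\cdots q_j\mapsto\prod_i(f\otimes q_i)\,v$. Identify $S^3(\mathbb C[t])$ with the symmetric polynomials in $t_1,t_2,t_3$. For $h\in\mathfrak h$ and $k\ge1$, the element $h\otimes t^k$ acts as multiplication by $-\alpha(h)(t_1^k+t_2^k+t_3^k)$. So the kernel in depth $3\alpha$ is an ideal.

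For a monic polynomial $p$ of degree $n$, define
$$\Lambda_p:\mathbb C[t]/(p)\to\mathbb C[[s]],\qquad \Lambda_p(q)=\frac1{2\pi i}\oint\frac{q(t)\,e^{st}}{p(t)}\,dt ,$$
where the contour is a large circle. For $d<n$, the lowest term of $\Lambda_p(t^d)$ is
$$\Lambda_{t^n}(t^d)=\frac{s^{n-1-d}}{(n-1-d)!}. \tag{8}$$
In particular $\Lambda_p$ is injective. It turns multiplication by $t$ into $d/ds$. It also embeds $S^3(\mathbb C[t]/(p))$ in the symmetric power series in $s_1,s_2,s_3$. Put $\sigma=s_1+s_2+s_3$.

Say that a highest weight module has *type* $(n,R)$ if:

- $f\otimes t^n\mathbb C[t]$ kills the cyclic vector;
- the map from $S^j(\mathbb C[t]/(t^n))$ to depth $j\alpha$ is injective for $j\le2$;
- for $j=3$, the kernel of this map is carried by $\Lambda_{t^n}$ onto $R$.

Here $R$ is a graded space of symmetric polynomials. Its elements of degree $e$ correspond to relations of $t$-degree $3(n-1)-e$. For a space $L$ of power series, let $\operatorname{in}L$ be the span of the lowest homogeneous components of its elements.

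**Lemma 4.** *If $M_a$ has type $(n_a,R_a)$ for each $a$, then $M_1*\cdots*M_N(z)$ has type*
$$\Big(\sum_an_a,\ \operatorname{in}\sum_ae^{z_a\sigma}R_a\Big).$$

*Proof.* Let $p=\prod_a(t-z_a)^{n_a}$, and write $\mathcal A=\mathbb C[t]/(p)=\bigoplus_a\mathcal A_a$ with $\mathcal A_a=\mathbb C[t]/(t-z_a)^{n_a}$. The space $f\otimes p\,\mathbb C[t]$ kills $v$. The resulting map $S(\mathcal A)=\bigotimes_a S(\mathcal A_a)\to T(z)$ is the tensor product of the maps for the individual factors. So it is injective in degrees $\le2$. Its kernel in degree $3$ is $\bigoplus_a\mathcal N_a$, where the ideal $\mathcal N_a\subset S^3(\mathcal A_a)$ is the kernel for $M_a^{z_a}$.

Let $g_a=\prod_{b\ne a}(t-z_b)^{-n_b}$, a unit of $\mathcal A_a$. For $q\in\mathcal A_a$, only the residue at $z_a$ contributes to $\Lambda_p(q)$, and
$$\Lambda_p(q)=e^{z_as}\,\Lambda_{t^{n_a}}\big((g_aq)(t+z_a)\big).$$
The symmetric unit $g_a(t_1)g_a(t_2)g_a(t_3)$ preserves the ideal $\mathcal N_a$. Hence $\Lambda_p(\mathcal N_a)=e^{z_a\sigma}R_a$.

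The relations of the fusion product are the top-degree components of the relations of $T(z)$. By (8), these correspond to the lowest components of their transforms. ∎

### The modules

For $k=2,3$ let $\kappa_k=\sum_{i=1}^3(s_i-\sigma/3)^k$. The polynomials $\sigma,\kappa_2,\kappa_3$ are algebraically independent, of degrees $1,2,3$. Set
$$R_\pm=\langle1,\ \sigma,\ \kappa_2,\ \sigma\kappa_2\pm\kappa_3\rangle,\qquad R'=\langle1,\ \sigma,\ \kappa_3\rangle .$$
Each of these spaces is stable under all the operators $\sum_i\partial_{s_i}^k$ with $k\geq1$. For $k=1$, the operator kills $\kappa_2$ and $\kappa_3$ and sends $\sigma$ to $3$. For $k\ge2$, it maps these spaces into $\langle1,\sigma\rangle$.

The module $V(3\omega)$ has type $(1,0)$. By Lemma 4, any fusion product $H$ of five copies of it has type $(5,0)$. Let $R$ be one of the three spaces above, and let $\mathcal N\subset H$ be the corresponding graded subspace of depth $3\alpha$.

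By the stability just noted, $\mathfrak h[t]$ preserves $\mathcal N$. The space $\mathcal N$ lies in $t$-degrees $\ge9$, whereas the depth $2\alpha$ part of $H$ lies in degrees $\le8$. Hence $\mathfrak n^+[t]\,\mathcal N=0$. So $U\mathcal N$ is a submodule, and $H/U\mathcal N$ has type $(5,R)$. Let $M_+,M_-,M'$ be the quotients obtained from $R_+,R_-,R'$.

In each computation below, the space in Lemma 4 is a direct sum of two parts.

The first part consists of series in $\sigma$ alone. It is the solution space of a linear differential equation with constant coefficients, of order $4$ for a double product and $6$ for a triple product. Its initial space is therefore $\langle1,\dots,\sigma^3\rangle$ or $\langle1,\dots,\sigma^5\rangle$, whatever the parameters or the bracketing.

The second part, which we call the *$\kappa$-part*, consists of series $\kappa_2\,G_2(\sigma)+\kappa_3\,G_3(\sigma)$. It has dimension $5$ for a triple product. To distinguish graded characters in depth $3\alpha$, it suffices to compare the degrees of its initial forms.

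### Part (1)

By affine invariance we may take $z=(1,-1,x)$. The $\kappa$-part for $(M_+,M_+,M')$ is given by
$$G_2=(a_1+b_1\sigma)e^{\sigma}+(a_2+b_2\sigma)e^{-\sigma},\qquad G_3=b_1e^\sigma+b_2e^{-\sigma}+ce^{x\sigma},$$
with five free constants. An element has order $\ge5$ exactly when $G_2=O(\sigma^3)$ and $G_3=O(\sigma^2)$.

The first condition says that $b_1=b_2=b$ and $G_2=2b(\sigma\cosh\sigma-\sinh\sigma)$. Then $G_3=2b\cosh\sigma+ce^{x\sigma}$, and the second condition says that $c=-2b$ and $cx=0$.

So an initial form of degree $\ge5$ occurs in the $\kappa$-part exactly when $x=0$. This is the condition $z_1+z_2=2z_3$, and (1) follows.

### Part (2)

Fuse $M_+$ and $M_-$ at $(1,-1)$. The $\kappa$-part has the basis
$$\kappa_2\cosh\sigma,\quad \kappa_2\sinh\sigma,\quad \kappa_3\cosh\sigma+\kappa_2\,\sigma\sinh\sigma,\quad \kappa_3\sinh\sigma+\kappa_2(\sigma\cosh\sigma-\sinh\sigma).$$
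Its initial space is $\langle\kappa_2,\sigma\kappa_2,\kappa_3,\sigma\kappa_3\rangle$. Now place $M_+*M_-$ at $0$ and $M'$ at $1$. This adjoins $e^\sigma\kappa_3$, which contributes the initial form $\sigma^2\kappa_3$. The degrees for $(M_+*M_-)*M'$ are therefore
$$2,\ 3,\ 3,\ 4,\ 5 .$$

Next fuse $M_-$ and $M'$ at $(0,1)$. The $\kappa$-part is $\langle\kappa_2,\ \sigma\kappa_2-\kappa_3,\ e^\sigma\kappa_3\rangle$, with initial space $\langle\kappa_2,\sigma\kappa_2,\kappa_3\rangle$. Place $M_-*M'$ at $0$ and $M_+$ at $1$. This adjoins $e^\sigma\kappa_2$ and $e^\sigma(\sigma\kappa_2+\kappa_3)$, which contribute $\sigma^2\kappa_2$ and $\sigma^2\kappa_2+\sigma\kappa_3$. The degrees for $M_+*(M_-*M')$ are therefore
$$2,\ 3,\ 3,\ 4,\ 4 .$$
The two lists differ, which proves (2). ∎

## 7. Consequences and remaining cases

Theorem B settles the conjecture as stated, negatively, for every simple Lie algebra.

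Every $V(\lambda)$ is a Chari–Venkatesh module, and also a Demazure module of sufficiently high level. Theorem A therefore shows that the positive results listed in Section 1 do not extend to either class as a whole. It also gives uncountably many non-isomorphic fusion products of irreducible modules, so these products have no presentation depending only on the highest weights.

For irreducible factors, the conjecture holds in rank one [FL, FF, CV] and fails in every rank at least three. We do not decide this restricted question for $A_2$, $B_2$ and $G_2$. We also do not know whether three irreducible factors can give a counterexample.
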